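\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\id}{\mathbb{I}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title[Resolvent estimates on Lipschitz domains]{Resolvent estimates on Lipschitz domains\\ via optimal transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove sharp $L^{q'}\to L^q$ bounds for the resolvent of the Dirichlet Laplacian, outside a parabolic neighborhood of the positive half-line, when both the boundary and the metric are only Lipschitz. In dimensions $n\geq10$ they cover every $q\geq 2$ for which the resolvent is bounded, and in lower dimensions they cover $2\leq q\leq 2(n+5)/(n+2)$. In every dimension we show that an eigenfunction of frequency $\lambda$ cannot concentrate on a set of volume much smaller than $\lambda^{-2(n-1)/3}$. These bounds are attained on a convex domain. The proof uses the Brenier map of the density $|u|^2$ as a multiplier in Rellich's identity.
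\end{abstract}

\maketitle

\section{Introduction and main result}

The uniform Sobolev inequalities of Kenig, Ruiz and Sogge \cite{KRS} have a counterpart on every smooth compact Riemannian manifold without boundary. In dimension $n\geq3$ it reads
\begin{equation}\label{eq:smooth}
\left\|(-\Delta_g-z)^{-1}f\right\|_q\leq C|z|^{n(\frac12-\frac1q)-1}\|f\|_{q'}\,,\qquad \frac{2(n+1)}{n-1}\leq q\leq\frac{2n}{n-2}\,,
\end{equation}
for $\im\sqrt z\geq\delta>0$, where the square root is taken in the upper half-plane. The upper endpoint is due to Dos Santos Ferreira, Kenig and Salo \cite{DKS}, and the lower one to Frank and Schimmer \cite{FS} and to Burq, Dos Santos Ferreira and Krupchyk \cite{BDK}. The restriction on $z$ is necessary on spheres \cite{BSSY,FS}. These inequalities are closely tied to Sogge's bounds on spectral clusters \cite{So}; see also \cite{Cu}.

Both types of estimates change when the geometry is not smooth. A smooth boundary supports whispering gallery modes. In that case the sharp cluster bounds were found by Smith and Sogge \cite{SS2} for $n=2$, and recently by Gao, Zhang and Zhang \cite{GZZ} for $n\geq3$. A Lipschitz metric can confine a wave of frequency $\lambda$ to a tube of radius $\lambda^{-2/3}$ \cite{SS1}. The $L^q$ norm of such a wave is $\lambda^{\sigma(q)}$ times its $L^2$ norm, where
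$$
\sigma(q)=\frac{2(n-1)}{3}\left(\frac12-\frac1q\right).
$$
For Lipschitz metrics on closed manifolds this is expected to be the worst behavior up to $q=2(n+2)/(n-1)$. Smith \cite{Sm} proved it for $q\leq2(n+1)/(n-1)$. Koch, Smith and Tataru \cite{KST1,KST2} settled the case $n=2$ up to logarithms, and in higher dimensions they obtained Sogge's bound for $q>(6n-2)/(n-1)$.

All these results rest on approximate solutions built from the geodesic or billiard flow. No such construction is available if the \emph{boundary} is Lipschitz, since flattening it produces coefficients which are merely bounded. We are not aware of a sharp cluster bound for general Lipschitz domains at any finite $q>2$. In this paper we prove such bounds, and the corresponding resolvent estimates, in all dimensions.

Let $M$ be a smooth compact manifold without boundary of dimension $n\geq2$, equipped with a Lipschitz metric $g$. Let $\Omega\subset M$ be open and let $m$ be a positive function on $\Omega$ with $m,1/m\in L^\infty$. We denote by $H=-m^{-1}\Delta_g$ the operator in $L^2(\Omega,m\dd\mathrm{vol}_g)$ associated with the form $\int|\nabla u|_g^2\dd\mathrm{vol}_g$ on $H^1_0(\Omega)$. Our standing assumption is that every point of $\overline\Omega$ has a coordinate neighborhood $U$, a non-empty open convex cone $\Gamma\subset\R^n$ and a constant $C$ such that, for $x\in\Omega\cap U$ and $h\in\Gamma$ with $x+h\in U$,
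\begin{equation}\label{eq:cone}
x+h\in\Omega\qquad\text{and}\qquad m(x+h)\geq m(x)-C|h|\,.
\end{equation}
The main example is a Lipschitz domain (or $\Omega=M$) with $m\equiv1$, in which case $H$ is the Dirichlet Laplacian. The assumption also holds if $m$ is Lipschitz on either side of an interior Lipschitz interface and has a nowhere vanishing jump across it. We put
$$
q_n=\frac{2(n+5)}{n+2}\,.
$$

\begin{theorem}\label{th:Res}
Let $\delta>0$ and $2\leq q\leq q_n$, and assume $q\leq 2n/(n-2)$ if $n\geq3$. Then there is a constant $C$ such that for all $f\in L^{q'}(\Omega)$ and all $z\in\C$ with $\im\sqrt z\geq\delta$,
\begin{equation}\label{eq:main}
\left\|(H-z)^{-1}f\right\|_q\leq C|z|^{\sigma(q)-\frac12}\|f\|_{q'}\,.
\end{equation}
\end{theorem}

For $q>2n/(n-2)$ the resolvent does not map $L^{q'}$ to $L^q$ at all. Since $q_n\geq2n/(n-2)$ for $n\geq10$, in these dimensions the theorem covers the entire range. At the Sobolev exponent $q=2n/(n-2)$ the factor on the right side is then $|z|^{(n-4)/(6n)}$.

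We deduce Theorem \ref{th:Res} from a bound on the projections $P_{\lambda,\Lambda}=\id_{[\lambda-\Lambda,\lambda+\Lambda]}(\sqrt H)$.

\begin{theorem}\label{th:cluster}
There is a constant $C$ such that for all $1\leq\Lambda\leq\lambda$ and $2\leq q\leq q_n$,
\begin{equation}\label{eq:cluster}
\left\|P_{\lambda,\Lambda}\right\|_{L^2\to L^q}\leq C\lambda^{\sigma(q)}\Lambda^{\frac{n+2}{3}(\frac12-\frac1q)}\,.
\end{equation}
\end{theorem}

For $n\geq8$ one has $q_n>2(n+1)/(n-1)$, so the range is larger than that in \cite{Sm} even when there is no boundary. In every dimension, Theorem \ref{th:cluster} determines how strongly an eigenfunction can be localized.

\begin{corollary}\label{cor}
Let $\lambda\geq1$ and $u=P_{\lambda,1}u$ with $\|u\|_2=1$. Then for all measurable $E\subset\Omega$ and all $0<p<2$,
$$
\int_E|u|^2\leq C\left(\lambda^{\frac{2(n-1)}3}|E|\right)^{\frac3{n+5}}\qquad\text{and}\qquad\|u\|_p\geq c_p\lambda^{\sigma(p)}\,.
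$$
In particular, $\|u\|_1\geq c\lambda^{-(n-1)/3}$.
\end{corollary}

Neither the powers of $\lambda$ and $|z|$ nor the parabolic region can be improved, even for convex Euclidean domains.

\begin{proposition}\label{th:opt}
Let $\Omega=\{(x',x'')\in\R^2\times\R^{n-2}:\,|x'|+|x''|<1\}$. There are normalized Dirichlet eigenfunctions $u_k$ with eigenvalues $\lambda_k^2\to\infty$ such that half of the mass of $u_k$ lies in a set of volume $O(\lambda_k^{-2(n-1)/3})$, and $\|u_k\|_p\lesssim\lambda_k^{\sigma(p)}$ for $0<p<2$. Moreover, for $q\geq2$ and uniformly in $0<\delta\leq1$,
$$
\|u_k\|_q\gtrsim\lambda_k^{\sigma(q)}\qquad\text{and}\qquad\left\|\left(-\Delta-(\lambda_k+\ii\delta)^2\right)^{-1}\right\|_{L^{q'}\to L^q}\gtrsim\delta^{-1}\lambda_k^{2\sigma(q)-1}\,.
$$
\end{proposition}

Our argument does not reach the exponent $2(n+2)/(n-1)$ which is expected to be critical for Lipschitz metrics. Accordingly, for $n\leq9$ it does not give \eqref{eq:main} beyond $q_n$. It also does not apply to Neumann boundary conditions.

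We now describe the idea of the proof in the case of a real, normalized Dirichlet eigenfunction of a Euclidean domain. With $\rho=u^2=\e^{-V}$, Rellich's identity \cite{Re} can be written as
$$
\int_\Omega\tr\left[\left(4\nabla u\otimes\nabla u-D^2\rho\right)D^2\phi\right]\dd x=2\int_{\partial\Omega}|\partial_\nu u|^2\,\partial_\nu\phi\,.
$$
On a Lipschitz domain the right side is at most $C\lambda^2\|\nabla\phi\|_\infty$, and this is all that we use about the boundary. After averaging over a wavelength, the matrix in parentheses splits into a non-negative matrix with trace $\gtrsim\lambda^2\rho$ and the `quantum pressure' $\rho D^2V$, which has no sign. We choose $\nabla\phi$ to be the optimal transport map from the averaged density to a Gaussian restricted to the unit ball. For this choice the quantum pressure contributes with the right sign, and it controls $\int\rho\|D^2\phi\|^3$. The non-negative part controls the smallest eigenvalue of $D^2\phi$. By the Monge--Amp\`ere equation the product of the eigenvalues is comparable to $\rho$, and so we arrive at an $L^q$ bound.

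Multipliers which depend on the solution are familiar from the interaction Morawetz inequality \cite{CKSTT}. Serre \cite{Se} used Brenier maps to prove higher integrability for divergence-free tensors which are positive, a property that the tensor above lacks. The inequality which replaces positivity, Proposition \ref{prop:key} below, is a matrix version with variable coefficients of a computation of Kolesnikov \cite{Ko1}, \cite[Section 6]{Ko2}, which in turn goes back to Caffarelli's contraction theorem \cite{Ca}. As far as we know, it has not been applied to eigenfunctions before.

\section{The Brenier map}\label{sec:Brenier}

Throughout this section $\lambda\geq1$, and $a$ is a Lipschitz function on $\R^n$ with values in the real symmetric matrices such that
\begin{equation}\label{eq:a}
C_0^{-1}\leq a\leq C_0\qquad\text{and}\qquad|\nabla a|\leq C_0\lambda^{-1}\id_{\{|x|<C_0\lambda\}}\,.
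\end{equation}
Moreover, $\rho=\e^{-V}$ is a smooth positive function on $\R^n$ with $\int(1+|x|^2)\rho\dd x<\infty$ and $\|D^2V\|\leq C_0$. Constants depend only on $n$ and $C_0$. Repeated indices are summed, and subscripts on $\phi$, $V$ and $\rho$ denote derivatives.

Consider the probability measure $\dd\gamma=c_n\e^{-|y|^2/2}\id_{\{|y|<1\}}\dd y$. By Brenier's theorem \cite{Br} there is a convex function $\phi$ whose gradient pushes $\rho\dd x/\|\rho\|_1$ forward to $\gamma$. We write $B=D^2\phi$ and denote the smallest and the largest eigenvalue of $B$ by $\beta_-$ and $\beta_+$.

\begin{lemma}\label{lem:Brenier}
The function $\phi$ has the following properties.
\begin{enumerate}[a)]
\item The map $\nabla\phi$ is a smooth diffeomorphism from $\R^n$ onto the open unit ball, and
\begin{equation}\label{eq:MA}
\rho=c_n\|\rho\|_1\,\e^{-|\nabla\phi|^2/2}\det B\,.
\end{equation}
\item One has $\beta_+\leq\sqrt{C_0}$.
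\item For every $r>0$ one has $\int_{|x|<r}\rho\tr B^{-1}\dd x\lesssim r\|\rho\|_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part a) is a special case of \cite[Theorem 1]{CF}: the source density is smooth and positive on $\R^n$, and the target density is smooth and bounded above and below on a bounded convex set.

Caffarelli's contraction theorem \cite{Ca}, in the form \cite[Theorem 2.2]{Ko2}, states that the Brenier map between probability densities proportional to $\e^{-V}$ and $\e^{-W}$ is $\sqrt{C_0}$-Lipschitz if $V,W\in C^2$, $D^2V\leq C_0$ and $D^2W\geq1$. We apply it with $W=|y|^2/2+k(|y|^2-1)_+^3$. As $k\to\infty$ the targets converge to $\gamma$, and the maps converge in measure to $\nabla\phi$ \cite[Corollary 5.23]{Vi}. This gives b).

For c), let $\nabla\psi$ be the inverse of $\nabla\phi$, where $\psi$ is the Legendre transform of $\phi$. Then
$$
\int_{|x|<r}\rho\tr B^{-1}\dd x=\|\rho\|_1\int_{|\nabla\psi|<r}\Delta\psi\dd\gamma\leq c_n\|\rho\|_1\sum_{i=1}^n\int_{|y|<1}\id_{\{|\partial_i\psi|<r\}}\,\partial_i^2\psi\dd y\,.
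$$
Since $\partial_i\psi$ is increasing in $y_i$, the integral with respect to $y_i$ in the $i$-th term is at most $2r$.
\end{proof}

The next inequality is the reason for our choice of multiplier.

\begin{proposition}\label{prop:key}
There are constants $c,C>0$ such that
$$
\int_{\R^n}\rho\tr\left(D^2V\,aBa\right)\dd x\geq c\int_{\R^n}\rho\,\beta_+^3\dd x-C\lambda^{-1}\|\rho\|_1\,.
$$
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $(b^{kl})=B^{-1}$ and $\mathcal Lw=b^{kl}\partial_k\partial_lw-\phi_k\partial_kw$. The cofactor matrix $(\det B)B^{-1}$ of a Hessian is divergence-free. Therefore \eqref{eq:MA} implies $\partial_k(\rho b^{kl})=-\rho\phi_l$, that is,
\begin{equation}\label{eq:div}
\rho\,\mathcal Lw=\partial_k\left(\rho\,b^{kl}\partial_lw\right).
\end{equation}
Taking the logarithm of \eqref{eq:MA} and differentiating gives $V_i=\phi_k\phi_{ki}-b^{kl}\phi_{kli}$. A second differentiation gives
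\begin{equation}\label{eq:twice}
D^2V=B^2+N-\mathcal LB\,,\qquad N_{ij}=\tr\left(B^{-1}(\partial_iB)B^{-1}(\partial_jB)\right),
\end{equation}
where $\mathcal L$ acts on each entry. Note that $N\geq0$, since it is the Gram matrix of the matrices $B^{-1/2}(\partial_iB)B^{-1/2}$.

\emph{Step 2.} Let $0\leq\chi\leq1$ be smooth, equal to one for $|x|\leq r$ and to zero for $|x|\geq2r$, with $|\nabla\chi|\lesssim1/r$. We multiply \eqref{eq:twice} by $\rho A$, where $A=\chi^2aBa\geq0$, take the trace and integrate.

The contribution of $N$ is non-negative. If $e$ is a unit vector with $Be=\beta_+e$, then
$$
\tr(B^2aBa)=\|B^{1/2}aB\|_{\mathrm{HS}}^2\geq\beta_+^2\,(ae)\cdot B(ae)\geq\beta_+^3\,(e\cdot ae)^2\geq C_0^{-2}\beta_+^3\,.
$$
Since $A$ is Lipschitz and compactly supported, \eqref{eq:div} yields
\begin{equation}\label{eq:parts}
-\int\rho\tr\left((\mathcal LB)A\right)\dd x=\int\rho\,b^{kl}\tr\left((\partial_kB)(\partial_lA)\right)\dd x\,.
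\end{equation}
Let $\partial$ be the derivative in the direction of any unit vector. We have $\tr((\partial B)a(\partial B)a)\geq C_0^{-2}\|\partial B\|_{\mathrm{HS}}^2$ and $\beta_+\leq\sqrt{C_0}$, and hence, almost everywhere,
\begin{align*}
\tr\left((\partial B)(\partial A)\right)&\geq C_0^{-2}\chi^2\|\partial B\|_{\mathrm{HS}}^2-C\chi\|\partial B\|_{\mathrm{HS}}\left(|\nabla\chi|+|\nabla a|\right)\\
&\geq-C'\left(|\nabla\chi|^2+|\nabla a|^2\right).
\end{align*}
We use this at each point for the directions of an orthonormal eigenbasis of $B$. By part c) of Lemma \ref{lem:Brenier} and \eqref{eq:a}, the right side of \eqref{eq:parts} is at least
$$
-C'\int\rho\tr B^{-1}\left(|\nabla\chi|^2+|\nabla a|^2\right)\dd x\geq-C''\left(r^{-1}+\lambda^{-1}\right)\|\rho\|_1\,.
$$
Altogether,
$$
\int\chi^2\rho\tr\left(D^2V\,aBa\right)\dd x\geq C_0^{-2}\int\chi^2\rho\,\beta_+^3\dd x-C''\left(r^{-1}+\lambda^{-1}\right)\|\rho\|_1\,.
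$$
Both integrands are bounded by a constant times $\rho$, so we can let $r\to\infty$.
\end{proof}

\section{A Rellich inequality}\label{sec:Rellich}

In this section we work in one coordinate chart, rescaled so that the wavelength is of order one. Let $\lambda^{-1}\leq\epsilon\leq1$, let $a$ satisfy \eqref{eq:a}, and let $\omega\subset U\subset\R^n$ be open sets. We assume that $C_0^{-1}\leq m\leq C_0$ on $\omega$ and that, for $x\in\omega$ and $h\in\Gamma$ with $x+h\in U$,
\begin{equation}\label{eq:conescaled}
x+h\in\omega\qquad\text{and}\qquad m(x+h)\geq m(x)-C_0\lambda^{-1}|h|\,.
\end{equation}
Let $v\in H^1_0(\omega)$ be a real function, with compact support in $U$, which satisfies weakly
\begin{equation}\label{eq:v}
-\dive(a\nabla v)=mv+f\quad\text{in}\ \omega\,,\qquad\|v\|_{H^1}\leq C_0\,,\qquad\|f\|_2\leq C_0\epsilon\,.
\end{equation}
We extend $v$ and $f$ by zero. Constants now depend only on $n$, $C_0$ and $\Gamma$.

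Testing the equation with $\eta v$ shows that, for every bounded Lipschitz function $\eta$,
\begin{equation}\label{eq:energy}
\int\eta\left(a\nabla v\cdot\nabla v-mv^2\right)\dd x=-\int v\,a\nabla v\cdot\nabla\eta\dd x+\int\eta fv\dd x\,.
\end{equation}
We need only one half of Rellich's identity. It can be obtained from an inner variation, without any information on the normal derivative of $v$.

\begin{lemma}\label{lem:Rellich}
Let $X$ be a smooth vector field on $\R^n$ which is bounded together with its first and second derivatives. Then
\begin{equation}\label{eq:Rellich}
\int a^{ij}\,\partial_jv\left(2\,\partial_kv\,\partial_iX^k+v\,\partial_i\dive X\right)\dd x\leq C\epsilon\left(\|X\|_\infty+\|\dive X\|_\infty\right).
\end{equation}
\end{lemma}

\begin{proof}
Adding a constant vector to $X$ does not change the left side. Since $\Gamma$ is an open cone, we may therefore assume that $X$ takes values in $\Gamma$, at the expense of a constant factor in $\|X\|_\infty$.

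For small $t>0$ the map $T_t(x)=x+tX(x)$ is a diffeomorphism of $\R^n$. By \eqref{eq:conescaled} it sends all points of $\omega$ near $\supp v$ into $\omega$. Hence $v_t=v\circ T_t^{-1}$ belongs to $H^1_0(\omega)$, and $\|v_t-v\|_2\lesssim t\|X\|_\infty$. Let $Q(w)=\int(a\nabla w\cdot\nabla w-mw^2)\dd x$. Testing \eqref{eq:v} with $v_t-v$ and dropping the gradient term in $Q(v_t-v)$, we find
$$
Q(v_t)-Q(v)=Q(v_t-v)+2\int f(v_t-v)\dd x\geq-Ct\epsilon\|X\|_\infty+O(t^2)\,.
$$
On the other hand, we can change variables in $Q(v_t)$. On $\omega\cap\supp v$ we have $a\circ T_t\leq a+Ct\lambda^{-1}\|X\|_\infty$ and $m\circ T_t\geq m-Ct\lambda^{-1}\|X\|_\infty$, and so
\begin{align*}
Q(v_t)-Q(v)&\leq t\int\left(\dive X\left(a\nabla v\cdot\nabla v-mv^2\right)-2a^{ij}\,\partial_jv\,\partial_kv\,\partial_iX^k\right)\dd x\\
&\qquad+Ct\lambda^{-1}\|X\|_\infty+O(t^2)\,.
\end{align*}
We compare the two bounds, divide by $t$ and let $t\to0$. The lemma then follows from \eqref{eq:energy} with $\eta=\dive X$.
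\end{proof}

For $0<\kappa\leq1$ let $G(x)=\exp(-\kappa\sqrt{1+|x|^2})$. This function is even and satisfies $|\nabla G|\leq\kappa G$ and $|\partial^\alpha G|\leq C_\alpha G$.

\begin{proposition}\label{prop:local}
There is a $\kappa$, depending only on $n$ and $C_0$, such that $\rho=G*v^2$ satisfies
$$
\int_{\R^n}\rho^{1+\frac3{n+2}}\dd x\leq C\epsilon\,.
$$
\end{proposition}

\begin{proof}
We may assume $v\not\equiv0$. Then $\rho=\e^{-V}$ is smooth, positive and exponentially decaying, $|\nabla\rho|\leq\kappa\rho$, and $\|D^2V\|\lesssim1$. After enlarging the constant $C_0$ there, we can use the notation and the results of Section \ref{sec:Brenier}.

\emph{Step 1.} We introduce the matrices
$$
K=G*(\nabla v\otimes\nabla v)\,,\qquad S=4K-\frac{\nabla\rho\otimes\nabla\rho}{\rho}\,,
$$
so that
\begin{equation}\label{eq:split}
4K-D^2\rho=S+\rho D^2V\,.
\end{equation}
Since $\nabla\rho=2G*(v\nabla v)$, the Cauchy--Schwarz inequality shows that $S\geq0$. Applying \eqref{eq:energy} to the translates of $G$ gives
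$$
C_0^{-1}\rho\leq C_0\tr K+C_0\kappa\sqrt{\rho\tr K}+G*|fv|\,.
$$
Thus $\rho\leq C_1(\tr K+G*|fv|)$ with $C_1\geq1$ depending only on $C_0$. We fix $\kappa=C_1^{-1/2}$. Then $\|\rho\|_1\lesssim1$ and
\begin{equation}\label{eq:trace}
\tr S\geq4\tr K-\kappa^2\rho\geq3C_1^{-1}\rho-4\,G*|fv|\,.
\end{equation}

\emph{Step 2.} We apply Lemma \ref{lem:Rellich} with $X=G*(a\nabla\phi)$. Since $|\nabla\phi|\leq1$, all derivatives of $X$ are bounded, and the right side of \eqref{eq:Rellich} is $O(\epsilon)$. By \eqref{eq:a},
$$
\partial_iX^k=G*(a^{kl}\phi_{li})+O(\lambda^{-1})\,,\qquad\partial_i\dive X=(\partial_kG)*(a^{kl}\phi_{li})+O(\lambda^{-1})
$$
uniformly on $\R^n$. We write these convolutions as integrals with respect to $y$ and replace the factor $a^{ij}(x)$ in \eqref{eq:Rellich} by $a^{ij}(y)$. This costs another $O(\lambda^{-1})$, because $|a(x)-a(y)|\lesssim\lambda^{-1}|x-y|$, the matrix $B$ is bounded, $|x|G(x)$ is integrable and $\|v\|_{H^1}\lesssim1$. The integration with respect to $x$ can now be carried out:
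$$
\int G(x-y)\,\partial_jv\,\partial_kv\dd x=K_{jk}(y)\,,\qquad\int(\partial_kG)(x-y)\,v\,\partial_jv\dd x=-\tfrac12\rho_{jk}(y)\,.
$$
Recalling that $\lambda^{-1}\leq\epsilon$, we obtain
\begin{equation}\label{eq:Morawetz}
\int\tr\left[\left(4K-D^2\rho\right)aBa\right]\dd y\leq C\epsilon\,.
\end{equation}

\emph{Step 3.} Since $S\geq0$, we have $\tr(SaBa)\geq C_0^{-2}\beta_-\tr S$. Together with \eqref{eq:trace}, the boundedness of $\beta_-$ and $\|fv\|_1\lesssim\epsilon$, this gives
$$
\int\tr(SaBa)\dd y\geq c\int\rho\,\beta_-\dd y-C\epsilon\,.
$$
We insert \eqref{eq:split} into \eqref{eq:Morawetz} and use Proposition \ref{prop:key} for the second term. The result is
\begin{equation}\label{eq:eigenvalues}
\int\rho\left(\beta_-+\beta_+^3\right)\dd y\leq C\epsilon\,.
\end{equation}
Finally, by the Monge--Amp\`ere equation \eqref{eq:MA},
$$
\rho\lesssim\det B\leq\beta_-\,\beta_+^{n-1}\leq\left(\beta_-+\beta_+^3\right)^{\frac{n+2}3}.
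$$
Thus $\rho^{3/(n+2)}\lesssim\beta_-+\beta_+^3$, and \eqref{eq:eigenvalues} is the claimed bound.
\end{proof}

\section{Resolvent estimates}

To remove the convolution in Proposition \ref{prop:local} we use the heat semigroup of $H$. Its kernel satisfies
\begin{equation}\label{eq:heat}
0\leq\e^{-tH}(x,y)\leq Ct^{-n/2}\e^{-c\,d_g(x,y)^2/t}\,,\qquad0<t\leq1\,.
\end{equation}
This is the Gaussian bound for uniformly elliptic operators with measurable coefficients on $M$ (see \cite{SC}), combined with the domain monotonicity of Dirichlet heat kernels.

\begin{proof}[Proof of Theorem \ref{th:cluster}]
The exponents in \eqref{eq:cluster} are affine in $1/q$ and vanish at $q=2$. By H\"older's inequality it therefore suffices to treat $q=q_n=2(1+\theta)$, where $\theta=3/(n+2)$. We have to show that
\begin{equation}\label{eq:goal}
\|u\|_q^q\lesssim\lambda^{n\theta-1}\Lambda
\end{equation}
whenever $u=P_{\lambda,\Lambda}u$ and $\|u\|_2=1$. Since $H$ is real, we may assume that $u$ is real. By the spectral theorem, $w=\e^{H/\lambda^2}u$ satisfies
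$$
\|w\|_2\lesssim1\,,\qquad\|\nabla w\|_2\lesssim\lambda\,,\qquad\|(H-\lambda^2)w\|_2\lesssim\lambda\Lambda\,.
$$
We take a finite smooth partition of unity on $\overline\Omega$ subordinate to the charts in \eqref{eq:cone}. It is enough to prove \eqref{eq:goal} with $u$ replaced by $u_\chi=\e^{-H/\lambda^2}(\chi w)$, where $\chi\in C_0^\infty(U)$ belongs to this partition.

Because $g$ is Lipschitz, in these coordinates
$$
-\partial_i\left(g^{ij}\partial_j(\chi w)\right)=\lambda^2m\chi w+F\quad\text{in}\ \Omega\cap U\,,\qquad\|F\|_2\lesssim\lambda\Lambda\,.
$$
Let $\tilde a$ be a uniformly positive Lipschitz matrix function on $\R^n$ which equals $(g^{ij})$ near $\supp\chi$ and is constant outside a compact set. We put
$$
v(x)=\lambda^{-n/2}(\chi w)(x/\lambda)\,,\qquad f(x)=\lambda^{-n/2-2}F(x/\lambda)\,,\qquad a(x)=\tilde a(x/\lambda)\,,
$$
and rescale $m$, $U$ and $\Omega\cap U$ accordingly. The assumptions of Section \ref{sec:Rellich} then hold with $\epsilon=\Lambda/\lambda$ and with $C_0$ independent of $\lambda$ and $\Lambda$.

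By \eqref{eq:heat} and the Cauchy--Schwarz inequality,
$$
|u_\chi(x)|^2\lesssim\lambda^n\int_\Omega\e^{-c\lambda^2d_g(x,y)^2}|\chi w(y)|^2\dd\mathrm{vol}_g(y)\,.
$$
On a fixed compact neighborhood of $\supp\chi$ in $U$ the right side is at most $C\lambda^n\rho(\lambda x)$, where $\rho=G*v^2$. Elsewhere it is bounded uniformly in $\lambda$. Proposition \ref{prop:local} therefore gives
$$
\|u_\chi\|_q^q\lesssim\lambda^{n\theta}\int_{\R^n}\rho^{1+\theta}\dd x+1\lesssim\lambda^{n\theta-1}\Lambda\,,
$$
where we used $n\theta\geq1$. This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The first bound follows from $\int_E|u|^2\leq|E|^{1-2/q_n}\|u\|_{q_n}^2$ and $1-2/q_n=3/(n+5)$. For the second one, write $1/2=t/p+(1-t)/q_n$. Then $1\leq\|u\|_p^t\|u\|_{q_n}^{1-t}$ and $t\sigma(p)+(1-t)\sigma(q_n)=0$.
\end{proof}

As in \cite{BSSY,Cu}, we pass to the resolvent by summing over spectral windows. No logarithm appears here, because the power of $\Lambda$ in \eqref{eq:cluster} is smaller than $1/2$.

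\begin{proof}[Proof of Theorem \ref{th:Res}]
We abbreviate $\lambda=|z|^{1/2}$, $s=1/2-1/q$ and $\tau=(n+2)s/3$. Note that $ns\leq1$ and $\tau\leq(n+2)/(2(n+5))<1/2$. The resolvent is the product of two factors $|H-z|^{-1/2}$ with a unitary operator in between. By duality, it suffices to show that
\begin{equation}\label{eq:half}
\left\||H-z|^{-1/2}\right\|_{L^2\to L^q}\lesssim\lambda^{\sigma(q)-\frac12}\,.
\end{equation}
Let $\zeta=|\re\sqrt z|+\ii\im\sqrt z$. Then $|\zeta|=\lambda$ and, for all $t\geq0$,
\begin{equation}\label{eq:symbol}
|t^2-z|=|t+\zeta|\,|t-\zeta|\geq\max\{t,\lambda\}\max\{|t-\lambda|,\delta\}\,.
\end{equation}
If $\delta\leq\lambda<1$, this is $\gtrsim1+t^2$, and \eqref{eq:half} is Sobolev's inequality.

Now let $\lambda\geq1$ and let $J$ be the largest integer with $2^J\leq\lambda$. We split the spectrum of $\sqrt H$ into the sets $|t-\lambda|\leq1$, the sets $2^{j-1}<|t-\lambda|\leq2^j$ with $1\leq j\leq J$, and the remainder. By \eqref{eq:symbol} and Theorem \ref{th:cluster}, the first $J+1$ pieces contribute to \eqref{eq:half} at most a constant times
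$$
\sum_{j=0}^J(2^j\lambda)^{-1/2}\lambda^{\sigma(q)}2^{j\tau}\lesssim\lambda^{\sigma(q)-\frac12}\,.
$$
On the remainder we have $|t-\lambda|>\lambda/2$, and so $|t^2-z|\gtrsim t^2+\lambda^2$. The Gagliardo--Nirenberg inequality gives $\|(H+\lambda^2)^{-1/2}\|_{L^2\to L^q}\lesssim\lambda^{ns-1}$. Since $ns-1=\sigma(q)+\tau-1<\sigma(q)-1/2$, the proof is complete.
\end{proof}

\section{Optimality for a convex domain}

For $n=2$ the domain in Proposition \ref{th:opt} is the disk, and the functions $u_k$ are the classical whispering gallery modes. In higher dimensions they travel along the circular edge $|x'|=1$, which confines them in all transversal directions.

\begin{proof}[Proof of Proposition \ref{th:opt}]
Let $(r,\vartheta)$ be polar coordinates for $x'$. For a large integer $k$ we put $h=k^{-2/3}$. Let $u_k$ be a normalized ground state of the Dirichlet Laplacian among functions of the form $\e^{\ii k\vartheta}w(r,x'')$, and let $\lambda_k^2$ be its eigenvalue. A trial function supported in $\{h<1-r<2h,\ |x''|<h\}$ shows that
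$$
k^2\leq\lambda_k^2\leq k^2+C(h^{-2}+k^2h)=k^2+2Ch^{-2}\,.
$$
With $\eta=\e^{(1-r)/h}$ we have the identity
$$
\int\left(|\nabla(\eta u_k)|^2-\lambda_k^2|\eta u_k|^2\right)\dd x=\int|\nabla\eta|^2|u_k|^2\dd x=h^{-2}\int|\eta u_k|^2\dd x\,.
$$
The angular derivative alone contributes $k^2r^{-2}|\eta u_k|^2\geq(k^2+h^{-3}(1-r))|\eta u_k|^2$ to the first integrand. Consequently,
$$
\int\left(\frac{1-r}h-2C-1\right)|\eta u_k|^2\dd x\leq0\,.
$$
Since $\eta$ is bounded where the first factor is less than one, it follows that $\|\eta u_k\|_2\lesssim1$.

Hence half of the mass of $u_k$ lies in a set $\{x\in\Omega:\,1-r\leq C'h\}$, whose volume is $O(h^{n-1})$. Moreover, $\int_\Omega\eta^{-t}\dd x\lesssim h^{n-1}$ for each $t>0$. H\"older's inequality turns these two facts into $\|u_k\|_q\gtrsim\lambda_k^{\sigma(q)}$ for $q\geq2$ and $\|u_k\|_p\lesssim\lambda_k^{\sigma(p)}$ for $p<2$, respectively.

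Finally, let $z=(\lambda_k+\ii\delta)^2$. By the spectral theorem, for $f\in L^2(\Omega)$,
$$
\left|\left\langle(-\Delta-z)^{-1}f,f\right\rangle\right|\geq\frac{\im z}{|\lambda_k^2-z|^2}\,|\langle f,u_k\rangle|^2\geq\frac{2}{5\delta\lambda_k}\,|\langle f,u_k\rangle|^2\,.
$$
Taking the supremum over $\|f\|_{q'}=1$ gives the lower bound for the resolvent.
\end{proof}

\end{document}
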